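\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

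\begin{document}

\title{Multiplicities and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero, a normal isolated singularity of
multiplicity $e$ and of dimension greater than
$2(e-1)\lfloor\log_2e\rfloor+2$ is a complete intersection. The proof
rests on a purity theorem for quotient stacks with solvable stabilizers.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}\label{s0}

A Noetherian local ring is a complete intersection if its completion is
the quotient of a regular local ring by a regular sequence. Since the work
of Barth and Hartshorne, one expects this property to hold for an isolated
singularity whose dimension is large compared with its other invariants.

Let $X$ be a smooth subvariety of dimension $n$ and degree $d$ of a complex
projective space. Hartshorne \cite[Theorem 3.3]{Ha74}, and Barth and Van de
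Ven (cf.\ \cite{Ba75}), showed that $X$ is a complete intersection if $n$
is large in terms of $d$. For better bounds and other proofs, see
\cite{BEL91,ESS,Pa24}. The recent preprint \cite{Pr26} reaches the sharp
range $d<n$, the Grassmannian $\mathrm{Gr}(2,5)$ being an exception. These
are results on standard graded rings, where the degree controls the
equations.

Let $A$ be a regular local ring of dimension $n$, and let $R=A/P$ be a
domain of dimension $r$ with an isolated singularity. In
\cite[Conjecture 5.1]{Ha74}, Hartshorne conjectured that $R$ is a complete
intersection if $r>(2n-1)/3$. Very little is known about this local
conjecture, and as stated it fails in characteristic $2$, cf.\ \cite{dJ19}.
Flenner \cite{Fl85} treated singularities which can be extended to
arbitrarily large dimension, and Huneke \cite{Hu85} gave a criterion which
involves the analytic spread of $P$. Huneke \cite{Hu82} also proved that a
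complete local ring of multiplicity $e$ which contains a field and
satisfies Serre's condition $(S_e)$ is Cohen--Macaulay. The local analogue
of the theorem of Hartshorne and Barth--Van de Ven asks whether a normal
isolated singularity of given multiplicity and large dimension is a
complete intersection. To our knowledge this was open, and it was not known
whether such a singularity is Cohen--Macaulay.

Here we settle this problem in characteristic zero. Set
\begin{equation}\label{eq:0.1}
N(e)=2(e-1)\lfloor\log_2e\rfloor+2.
\end{equation}
Our main result, Theorem \ref{t4.2}, says that \emph{an excellent local
ring of multiplicity $e$ which contains $\Q$, satisfies $(S_2)$, and is a
complete intersection in codimension $\leq N(e)$, is a complete
intersection}. The ring need not be graded or reduced, and its embedding
dimension is arbitrary. One cannot replace $N(e)$ by $e$, so the bound is
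optimal up to a factor $O(\log e)$. In Theorem \ref{t4.3} we deduce
Hartshorne's local conjecture for excellent rings containing $\Q$ in the
range $r>N(e)$. Outside this range we leave the conjecture open.

A Noether normalization presents the ring as a branched covering of a
regular base, and we show that this covering extends across its bad locus.
Lazarsfeld's theorem \cite{La80} that a smooth triple covering of $\PP^n$,
$n\geq4$, embeds in a line bundle is an early result of this kind. Our
extension theorem, Theorem \ref{t3.4}, applies to maps into a smooth
quotient stack with solvable stabilizers. For coverings, the required
solvability is Halperin's conjecture, proved by Kraft and Procesi
\cite{KP87} in the graded case and by Schulze \cite{Sc10} and Perepechko
\cite{Pe14} in general. We also use Auslander's rigidity of Tor
\cite{Au61}, in the manner of Jothilingam \cite{Jo75}, and a variant of the
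local Barth theorem of Ogus \cite{Og73}, which we prove by restriction to
the diagonal as in \cite{FL81}. The idea of studying bundles on a punctured
spectrum through reduction modulo $p$ and absolute integral closures
appears in the work of Bhatt and de Jong \cite{BdJ14}.

The plan is the following. Section \ref{s1} describes the stack of
coverings with complete intersection fibres. Section \ref{s2} shows that
the freeness of a vector bundle near a puncture can be tested on a singular
variety of dimension at least three. Section \ref{s3} produces such a
variety and proves the purity theorem. Section \ref{s4} contains the
applications to local rings.

\section{Complete intersection coverings}\label{s1}

Let $d\geq1$. Set
\begin{equation}\label{eq:1.1}
c(d)=(d-1)\lfloor\log_2d\rfloor,\qquad\text{so that}\quad N(d)=2c(d)+2.
\end{equation}
A ring $R$ is a complete intersection in codimension $\leq s$ if $R_\fp$ is
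a complete intersection for each prime $\fp$ of height $\leq s$.

\begin{defn}\label{d1.1}
A \emph{complete intersection covering} of degree $d$ is a finite locally
free morphism of degree $d$ whose fibres are local complete intersections.
\end{defn}

Let $\mM_d$ be the affine $\Q$-scheme which parametrizes the commutative,
associative and unital algebra structures on a free module with a basis of
$d$ elements. The group $\GL_d$ acts on $\mM_d$ by change of basis, and the
stabilizer of an algebra is its automorphism group. In a finite flat
family, the fibres which are local complete intersections form an open
subset of the base. Let $\mU_d\subset\mM_d$ be this open subset. A complete
intersection covering of degree $d$ of a $\Q$-scheme $T$ is then the same
as a morphism from $T$ to the quotient stack $[\mU_d/\GL_d]$.

\begin{prop}\label{p1.2}
The scheme $\mU_d$ is smooth. For each point of $\mU_d(\C)$, the identity
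component of the stabilizer is solvable, and the orbit has codimension at
most $c(d)$.
\end{prop}

\begin{proof}
A point of $\mU_d(\C)$ is an algebra $A=\prod_iA_i$, where
\begin{equation}\label{eq:1.2}
A_i=\C[[y_1,\dots,y_{\nu_i}]]/(f_1,\dots,f_{\nu_i}),\qquad f_j\in(y)^2.
\end{equation}
Every flat deformation of $A_i$ over an Artin local $\C$-algebra is
obtained by deforming the $f_j$, and every deformation of the $f_j$ is
flat. So there is no obstruction, and $\mU_d$ is smooth.

The ring $\C[[y]]$ is finite, free and generically \'etale over
$\C[[f_1,\dots,f_{\nu_i}]]$. Thus $A$ lies in the closure of the orbit of
the algebra $\C^d$, whose stabilizer is finite. It follows that
$\dim\mU_d=d^2$, and that the orbit of $A$ has codimension $\dim\Aut(A)$.

We have $\Aut(A)^0=\prod_i\Aut(A_i)^0$. By \cite[Corollary 2]{Sc10} (see
also \cite[\S1]{Pe14}), the group $\Aut(A_i)^0$ is solvable for every
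finite dimensional algebra of the form \eqref{eq:1.2}. Put
$\ell_i=\dim A_i$. As $f_j\in(y)^2$, we have $\ell_i\geq2^{\nu_i}$. An
automorphism of $A_i$ is determined by the images of the $y_j$ in the
maximal ideal. Hence
\begin{equation}\label{eq:1.3}
\dim\Aut(A)\leq\sum_i\nu_i(\ell_i-1)\leq(d-1)\lfloor\log_2d\rfloor,
\end{equation}
which is the last assertion.
\end{proof}

\begin{prop}\label{p1.3}
Let $R$ be a complete Noetherian local ring of multiplicity $e$ which
contains $\Q$ and satisfies $(S_2)$. Then $R$ is a finite reflexive module
of rank $e$ over a subring $S=K[[x_1,\dots,x_m]]$, with $K$ a field. If $R$
is a complete intersection in codimension $\leq s$, then
$\Spec R\to\Spec S$ is a complete intersection covering over an open set
whose complement has codimension $>s$.
\end{prop}

\begin{proof}
Let $K$ be a coefficient field. As $K$ is infinite, the maximal ideal has a
reduction generated by a system of parameters $x_1,\dots,x_m$. Then $R$ is
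finite over $S=K[[x]]$, and its rank is the multiplicity of the ideal
$(x)$, which is $e$.

A catenary local ring which satisfies $(S_2)$ is equidimensional
\cite[5.10.9]{EGA}. So if $\fp\subset R$ lies over $\fq\subset S$, these two
primes have the same height. It follows that $R$ satisfies $(S_2)$ as an
$S$-module, so it is reflexive. If $\fq$ has height $\leq s$, then all the
$R_\fp$ with $\fp$ over $\fq$ are Cohen--Macaulay, and $R_\fq$ is free over
$S_\fq$. Moreover $R_\fp/\fq R_\fp$ is the quotient of a complete
intersection by a regular sequence. The set of primes $\fq$ at which $R$ is
free with complete intersection fibre is open, and the proposition follows.
\end{proof}

\begin{exam}\label{x1.4}
Let $e\geq3$. The variety of $2\times e$ matrices of rank $\leq1$ has a
normal isolated singularity of multiplicity $e$ and dimension $e+1$, which
is not a complete intersection.

Let $D$ be a divisor of degree $e$ on an elliptic curve $C$. Adding the
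residual point defines a covering
$\mathrm{Sym}^{e-1}C\to|D|=\PP^{e-1}$ of degree $e$, cf.\ \cite{La80}. The
section ring of the pull-back of $\mO(1)$ has a normal isolated singularity
of dimension $e$ and multiplicity $\leq e$. It is not Cohen--Macaulay,
because $H^1(\mathrm{Sym}^{e-1}C,\mO)\neq0$.
\end{exam}

\section{A freeness criterion for vector bundles}\label{s2}

Let $k$ be a field. Let $S=k[[x_1,\dots,x_m]]$, with maximal ideal $\fm$,
and let $U=\Spec S\setminus\{\fm\}$. If $B$ is an $S$-algebra, let $U_B$ be
the preimage of $U$ in $\Spec B$. We call $B$ complete if
$B=\varprojlim B/\fm^jB$. We do not assume that $B$ is Noetherian.

\begin{lemma}\label{l2.1}
Let $B$ be a complete $S$-algebra and let $Q$ be a finite $S$-module. If
$\Tor_1^S(Q,B)=0$, then $\Tor_i^S(Q,B)=0$ for all $i\geq1$.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{Au61}. Let $b_j\in B$ be the image of $x_j$.
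Consider $B'=B[[t_1,\dots,t_m]]$ as an $S$-algebra through
$x_j\mapsto t_j$. It is the $\fm$-adic completion of the free $S$-module
$S\otimes_kB$, so it is flat over $S$. The ring $B'$ is complete for the
ideal $J=(t,b)$, and $t_j\mapsto t_j-b_j$ defines an automorphism of $B'$.
So the $y_j=t_j-b_j$ form a regular sequence, and $B'/(y)=B$ as
$S$-algebras. Let $H_i^{(j)}$ be the Koszul homology of $y_1,\dots,y_j$ on
$Q\otimes_SB'$. Then
\begin{equation}\label{eq:2.1}
\Tor_i^S(Q,B)=H_i^{(m)},
\end{equation}
and we have exact sequences
\begin{equation}\label{eq:2.2}
0\to H_i^{(j-1)}/y_jH_i^{(j-1)}\to H_i^{(j)}\to H_{i-1}^{(j-1)}.
\end{equation}

The derived $J$-complete modules contain the $J$-adically complete ones and
are stable under kernels and cokernels. Such a module $H$ vanishes if
$H=JH$ \cite[Tag 091N]{St}. Since $Q\otimes_SB'$ is finitely presented over
$B'$, each $H_i^{(j)}$ is derived $J$-complete. If $H_1^{(m)}=0$, then
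\eqref{eq:2.2} and descending induction give $H_1^{(j)}=0$ for all $j$. By
\eqref{eq:2.2} and ascending induction on $j$, we get $H_i^{(j)}=0$ for all
$i\geq1$. We conclude by \eqref{eq:2.1}.
\end{proof}

Let $M$ be a finite reflexive $S$-module whose restriction $E$ to $U$ is a
vector bundle of rank $r$.

\begin{prop}\label{p2.2}
Let $B\neq0$ be a complete $S$-algebra such that $H^i_\fm(B)=0$ for
$i\leq2$. If the pull-back of $E$ to $U_B$ is trivial, then $M$ is free.
\end{prop}

\begin{proof}
By assumption,
\begin{equation}\label{eq:2.3}
H^0(U_B,\mO)=B,\qquad H^1(U_B,\mO)=0,\qquad B/\fm B\neq0.
\end{equation}
Let $F_\bullet\to M$ be a resolution by finite free modules. It is locally
split on $U$. So $0\to E^*\to F_0^*\to F_1^*\to F_2^*$ is exact after
pull-back to $U_B$. Taking global sections and using \eqref{eq:2.3}, we get
an exact sequence
\begin{equation}\label{eq:2.4}
0\to B^r\to F_0^*\otimes B\to F_1^*\otimes B\to F_2^*\otimes B.
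\end{equation}
Let $K$, $I$, $Q$ be the kernel, the image and the cokernel of
$F_1^*\to F_2^*$. By \eqref{eq:2.4}, an element of $F_1^*\otimes B$ which
vanishes in $F_2^*\otimes B$ comes from $F_0^*\otimes B$, so it vanishes in
$I\otimes B$. This means that $\Tor_1^S(Q,B)=0$. By Lemma \ref{l2.1},
\begin{equation}\label{eq:2.5}
\Tor_i^S(Q,B)=0\qquad\text{for all }i\geq1.
\end{equation}
Thus $K\otimes B$ is the kernel of $F_1^*\otimes B\to F_2^*\otimes B$. By
\eqref{eq:2.4}, the map $F_0^*\otimes B\to K\otimes B$ is surjective. As
$B/\fm B\neq0$, Nakayama's lemma shows that $F_0^*\to K$ is surjective. So
the sequence
\begin{equation}\label{eq:2.6}
0\to M^*\to F_0^*\to F_1^*\to F_2^*\to Q\to0
\end{equation}
is exact. By \eqref{eq:2.5}, it remains exact after tensoring with $B$.
Comparing with \eqref{eq:2.4}, we find $M^*\otimes B\simeq B^r$. On passing
to a residue field of $B/\fm B$, we obtain $\dim_kM^*/\fm M^*=r$. As $M^*$
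has rank $r$, it is free, and so is $M=M^{**}$.
\end{proof}

\begin{prop}\label{p2.3}
Suppose that $k$ has characteristic $p>0$. Let $S\to R$ be a finite
homomorphism to a local domain of dimension $\geq3$. If the pull-back of
$E$ to $U_R$ has a filtration whose quotients are line bundles of finite
order, then $M$ is free.
\end{prop}

\begin{proof}
Let $R^+$ be the integral closure of $R$ in an algebraic closure of its
fraction field, and let $B$ be the $\fm$-adic completion of $R^+$. By the
theorem of Hochster and Huneke \cite{HH92}, a system of parameters of $R$
is a regular sequence on $R^+$. It is then a regular sequence on $B$, and
$B\neq0$ \cite[\S8.5]{BH98}. So $H^i_\fm(B)=0$ for $i\leq2$, and
\eqref{eq:2.3} holds.

A line bundle of finite order on $U_R$ becomes trivial on the associated
finite cyclic covering. The morphism $U_{R^+}\to U_R$ factors through this
covering, since $U_{R^+}$ is normal and its function field is algebraically
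closed. Thus on $U_B$, the bundle $E$ is an iterated extension of trivial
line bundles. By \eqref{eq:2.3} it is trivial, and Proposition \ref{p2.2}
applies.
\end{proof}

We now pass to characteristic zero. Let $T$ be a smooth connected complex
affine variety, let $0\in T$ be a closed point, and put
$T^\circ=T\setminus\{0\}$. Let $g:V\to T$ be a finite morphism from a
normal irreducible variety of dimension $\geq3$, such that $0\in g(V)$. Put
$V^\circ=g^{-1}(T^\circ)$.

\begin{prop}\label{p2.4}
Let $E$ be a vector bundle on $T^\circ$. Suppose that $g^*E$ has a
filtration whose quotients are line bundles $L_1,\dots,L_r$ on $V^\circ$,
and that for some Euclidean open neighbourhood $\Omega$ of $0$,
\begin{equation}\label{eq:2.7}
c_1(L_j)=0\quad\text{in }H^2\big(g^{-1}(\Omega\setminus\{0\}),\Q\big),
\qquad1\leq j\leq r.
\end{equation}
Then $E$ extends to a vector bundle on $T$.
\end{prop}

\begin{proof}
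Let $\rho:\widetilde V\to V$ be a projective resolution such that the
preimage of $0$ is supported on a divisor $D$ with smooth components $D_i$.
The $D_i$ are projective. Extend $\rho^*L_j$ to a line bundle
$\widetilde L_j$ on $\widetilde V$. Let $\widetilde\Omega$ be the preimage
of $\Omega$ in $\widetilde V$. We have the exact sequence
\begin{equation}\label{eq:2.8}
\bigoplus_i\Q\,[D_i]=H^2_D(\widetilde\Omega,\Q)\to
H^2(\widetilde\Omega,\Q)\to H^2(\widetilde\Omega\setminus D,\Q).
\end{equation}
By \eqref{eq:2.7} and \eqref{eq:2.8}, there are integers $a>0$ and $a_{ij}$
such that
\begin{equation}\label{eq:2.9}
\Lambda_j=\widetilde L_j^{\,a}\Big(\sum_ia_{ij}D_i\Big)
\end{equation}
has trivial rational first Chern class on $\widetilde\Omega$. After passing
to a power, each $\Lambda_j|_{D_i}$ is algebraically equivalent to zero.

Let $\overline E$ be the reflexive extension of $E$ to $T$. It is the
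kernel of a map between two finite free $\mO_T$-modules. We have to show
that its fibre at $0$ has dimension $r$.

Spread all these data out over a finitely generated $\Z$-subalgebra of
$\C$. Reduce at a general closed point, and extend the residue field to
$k=\overline\F_p$. We keep the same notation. By generic flatness,
$\overline E$ is still the kernel of a map of free modules, so it is
reflexive, and the dimension of its fibre at $0$ is unchanged. Also $T$
remains smooth, $V$ remains normal and irreducible of the same dimension,
and $\rho$ remains a projective resolution. The preimage of $0$ is still
supported on $D$. The filtration, the relation \eqref{eq:2.9} and the
algebraic triviality of $\Lambda_j|_{D_i}$ are preserved.

By \eqref{eq:2.9}, $\Lambda_j$ is trivial on the fibre of $\rho$ over each
point of $V^\circ$. On the other fibres it is numerically trivial. It has
finite order there, as these fibres are projective schemes over
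$\overline\F_p$ \cite[Lemma 2.16]{Ke99}. By
\cite[Theorem 1.1]{CT20}, for a projective morphism of Noetherian
$\F_p$-schemes, a line bundle which is semiample on the fibre over every
point is relatively semiample. So $\Lambda_j$ is $\rho$-semiample.

Fix $v\in g^{-1}(0)$. Choose $b>0$ such that $\Lambda_j^b$ is relatively
generated and is trivial on $\rho^{-1}(v)$. Over a neighbourhood of $v$,
take a section of $\Lambda_j^b$ which is nonzero at some point of
$\rho^{-1}(v)$. As this fibre is connected and projective, the section has
no zero on it. So $\Lambda_j^b$ is trivial over a neighbourhood of $v$.
Since $\rho_*\mO_{\widetilde V}=\mO_V$, we deduce from \eqref{eq:2.9} that
$L_j^{ab}$ is trivial on a punctured neighbourhood of $v$.

We apply Proposition \ref{p2.3} to $S=\widehat\mO_{T,0}$,
$R=\widehat\mO_{V,v}$ and $M=\overline E\otimes S$. It shows that the fibre
of $\overline E$ at $0$ has dimension $r$.
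\end{proof}

\section{Purity for quotients with solvable stabilizers}\label{s3}

Let $k$ be a subfield of $\C$, and let $G=\GL_n$. Let $\mM$ be an affine
$G$-scheme of finite type over $k$, and let $\mU\subset\mM$ be a smooth
invariant open subset. Let $c\geq0$ be an integer. In this section we
assume that for every $u\in\mU(\C)$,
\begin{equation}\label{eq:3.1}
G_u^0\ \text{is solvable},\qquad\dim_u\mU-\dim Gu\leq c,
\end{equation}
where $G_u^0$ is the identity component of the stabilizer.

A morphism $\phi:X\to[\mU/G]$ consists of a vector bundle of rank $n$ on
$X$ and a section of the associated bundle with fibre $\mU$. Zariski
locally, it lifts to a morphism to $\mU$. If $C\subset\mU$ is invariant and
$\mE$ is an equivariant vector bundle on $\mU$, then $\phi^{-1}(C)$ and
$\phi^*\mE$ are well defined.

Until Theorem \ref{t3.4} we work over $\C$. We take $T$, $0$, $T^\circ$ as
in Proposition \ref{p2.4}, and we put $m=\dim T$. We begin with a
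topological lemma.

\begin{lemma}\label{l3.1}
Let $Z\subset T^\circ$ be a closed subset which, near each of its points,
is the zero set of $c$ regular functions. Let $W\to Z$ be a finite \'etale
covering. Let $\Omega$ be a sufficiently small ball around $0$, and let
$W_\Omega$ be its preimage in $W$. If $m\geq2c+3$, then
$H^2(W_\Omega,\Q)=0$.
\end{lemma}

\begin{proof}
We use three properties of the perverse $t$-structure on constructible
complexes of $\Q$-vector spaces \cite[2.2.5, 4.1.10, 4.2.8]{BBD}. Direct
image by a quasi-finite morphism preserves $\pD^{\geq a}$. Restriction to a
closed subset which is locally the zero set of $l$ functions maps
$\pD^{\geq a}$ to $\pD^{\geq a-l}$. The exterior product maps
$\pD^{\geq a}\times\pD^{\geq b}$ to $\pD^{\geq a+b}$.

Since $\Q_{T^\circ}\in\pD^{\geq m}$, the sheaves $\Q_Z$ and $\Q_W$ lie in
$\pD^{\geq m-c}$. Let $q:W\to T$ be the natural map, and put
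$\mF=Rq_*\Q_W$. Then $\mF\in\pD^{\geq m-c}$. The diagonal of $T\times T$ is
locally defined by $m$ functions, so
$\mF\otimes\mF\in\pD^{\geq m-2c}$. In particular,
\begin{equation}\label{eq:3.2}
H^i_{\{0\}}(T,\mF\otimes\mF)=0\qquad\text{for }i\leq2.
\end{equation}
The stalk of $\mF\otimes\mF$ at $0$ has cohomology
$H^\bullet(W_\Omega)\otimes H^\bullet(W_\Omega)$. As $q$ is finite over
$T^\circ$, the restriction of $\mF\otimes\mF$ to $T^\circ$ is the direct
image of the constant sheaf on $W\times_ZW$. By \eqref{eq:3.2}, the map
\begin{equation}\label{eq:3.3}
\begin{split}
H^\bullet(W_\Omega)\otimes H^\bullet(W_\Omega)&\to
H^\bullet(W_\Omega\times_ZW_\Omega),\\
\alpha\otimes\beta&\mapsto p_1^*\alpha\cup p_2^*\beta,
\end{split}
\end{equation}
is bijective in degree $0$ and injective in degree $2$.

Let $W'$ be a connected component of $W_\Omega$. By the assertion in degree
$0$, the space $W'\times_ZW'$ is connected. Its diagonal is open and
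closed, so it is the whole space. Let $\alpha\in H^2(W')$, and let
$1'\in H^0(W')$ be the unit. Then $\alpha\otimes1'-1'\otimes\alpha$ lies in
the kernel of \eqref{eq:3.3}. Hence $\alpha=0$.
\end{proof}

Let $\phi:T^\circ\to[\mU/G]$ be a morphism. To shrink $T$ means to replace
it by an affine open neighbourhood of $0$.

\begin{lemma}\label{l3.2}
Suppose that $m\geq c+2$. After shrinking $T$, there is an orbit
$O\subset\mU$ such that $Z=\phi^{-1}(O)$ is closed in $T^\circ$ and has $0$
in its closure. Near each of its points, $Z$ is the zero set of $c$ regular
functions.
\end{lemma}

\begin{proof}
Consider the closed invariant subsets $C\subset\mU$ such that $0$ lies in
the closure of $\phi^{-1}(C)$. The set $\mU$ is one of them. Choose a
minimal one, $C$. It is irreducible, as $G$ is connected. By minimality, if
$C'\subset C$ is a nonempty invariant open subset, then
\begin{equation}\label{eq:3.4}
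\phi^{-1}(C')=\phi^{-1}(C)\qquad\text{after shrinking }T.
\end{equation}
Since $C$ contains an orbit, its codimension in the smooth variety $\mU$ is
at most $c$. So each irreducible component of $\phi^{-1}(C)$ has dimension
at least $m-c\geq2$.

Suppose that $C$ has no dense orbit. By Rosenlicht's theorem, there is a
nonconstant invariant regular function $f$ on a nonempty invariant open
subset $C'\subset C$. Shrink $T$ so that \eqref{eq:3.4} holds. Let $Y$ be
the normalization of a component of the closure of $\phi^{-1}(C)$ which
passes through $0$, and let $y\in Y$ lie over $0$. The function
$f\circ\phi$ is regular on $Y$ outside a finite set. As $\dim Y\geq2$, it
extends to $Y$. Let $\lambda$ be its value at $y$. The zero set of
$f\circ\phi-\lambda$ has positive dimension at $y$. So the closure of
$\{f=\lambda\}$ in $C$ contradicts the minimality of $C$.

Thus $C$ has an open orbit $O$. We get the first assertion from
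\eqref{eq:3.4} with $C'=O$. The second one holds because $O$ is a smooth
locally closed subvariety of $\mU$ of codimension at most $c$.
\end{proof}

\begin{prop}\label{p3.3}
If $m\geq2c+3$, then $\phi$ extends to $T$.
\end{prop}

\begin{proof}
The question is local at $0$, so we may shrink $T$. Let $\mE$ be an
equivariant vector bundle on $\mU$. We first prove that
\begin{equation}\label{eq:3.5}
\phi^*\mE\ \text{is trivial after shrinking }T.
\end{equation}
Take $O=Gu$ and $Z$ as in Lemma \ref{l3.2}, and give $Z$ its reduced
structure. Then $\phi|_Z$ factors through $[O/G]$, so it defines a
$G_u$-torsor $P\to Z$. The quotient $W=P/G_u^0$ is a finite \'etale
covering of $Z$. The pull-back of $\phi^*\mE$ to $W$ is associated with the
$G_u^0$-torsor $P\to W$ and the representation $\mE_u$. By \eqref{eq:3.1}
and the Lie--Kolchin theorem, it has a filtration whose quotients are line
bundles. By Lemma \ref{l3.1}, their rational first Chern classes vanish on
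$W_\Omega$.

Choose an irreducible component $W_1$ of $W$ such that the closure $Y$ of
its image in $T$ contains $0$. Let $V$ be the normalization of $Y$ in the
function field of $W_1$. Then $V$ is finite over $T$, and
$\dim V\geq m-c\geq3$. Since $W_1$ is finite over $T^\circ$, the variety
$V^\circ$ is the normalization of $W_1$. By Proposition \ref{p2.4}, we get
\eqref{eq:3.5}.

We apply \eqref{eq:3.5} to the standard representation of $G$. Then $\phi$
is induced by a morphism $\psi:T^\circ\to\mU$. As $\mM$ is affine, $\psi$
extends to a morphism $\overline\psi:T\to\mM$. It remains to prove that
$\overline\psi(0)\in\mU$.

Choose a finite dimensional invariant subspace $F\subset\mO(\mM)$ whose
common zero set is $\mM\setminus\mU$. We have an exact sequence of
equivariant vector bundles on $\mU$,
\begin{equation}\label{eq:3.6}
0\to\mK\to F\otimes\mO_\mU\to\mO_\mU\to0.
\end{equation}
By \eqref{eq:3.5}, we may assume that $\psi^*\mK$ is trivial. As $T$ is
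affine and $m\geq3$, we have $H^1(T^\circ,\psi^*\mK)=0$. By \eqref{eq:3.6},
the functions $f\circ\overline\psi$, $f\in F$, generate the unit ideal of
$\mO(T^\circ)=\mO(T)$. So $\overline\psi(0)\in\mU$.
\end{proof}

\begin{thm}\label{t3.4}
Assume \eqref{eq:3.1}. Let $X$ be a regular Noetherian $k$-scheme, and let
$X^\circ\subset X$ be an open subset whose complement has codimension at
least $2c+3$. Then every $k$-morphism $\phi:X^\circ\to[\mU/G]$ extends to
$X$, uniquely up to unique isomorphism.
\end{thm}

\begin{proof}
The pair $(\mM,\mU)$ is defined over a finitely generated subfield of $k$.
So we may assume that $k$ is finitely generated over $\Q$.

The vector bundle which underlies $\phi$ has a unique reflexive extension
to $X$. On the open set where this extension is locally free, the section
of the associated bundle with fibre $\mM$ extends uniquely, because $\mM$
is affine. Let $X'$ be the open subset where, in addition, this section
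takes its values in $\mU$. This proves uniqueness, and shows that $X'$ is
the largest open set to which $\phi$ extends. Its formation commutes with
flat base change between regular schemes.

Suppose that $X'\neq X$. Let $\eta$ be a generic point of $X\setminus X'$,
and put $S=\mO_{X,\eta}$. Then $m=\dim S\geq2c+3$, and $\phi$ is defined on
the punctured spectrum of $S$. It suffices to extend $\phi$ to $\Spec S$,
as this contradicts the choice of $\eta$.

Assume first that $X$ is of finite type over $k$. Then $S$ is the local
ring at a closed point of a smooth variety over a finitely generated
extension $K$ of $k$. We embed $K$ in $\C$ over $k$, extend scalars, and
apply Proposition \ref{p3.3}. This proves the theorem in this case.

In general, Popescu's theorem \cite{Po86} shows that $S$ is a filtered
colimit of smooth $k$-algebras $S_\lambda$. Let $x_1,\dots,x_m$ be a
regular system of parameters of $S$. For large $\lambda$, the $x_i$ lift to
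$S_\lambda$, and $\phi$ is the pull-back of a morphism
\begin{equation}\label{eq:3.7}
\phi_\lambda:\Spec S_\lambda\setminus V(x_1,\dots,x_m)\to[\mU/G].
\end{equation}
Let $\fp\in\Spec S_\lambda$ be the image of $\eta$. The $x_i$ are linearly
independent in the cotangent space at $\fp$, since this is true of their
images in the cotangent space at $\eta$. So $V(x_1,\dots,x_m)$ has
codimension $m$ near $\fp$. By the first case, \eqref{eq:3.7} extends to a
neighbourhood of $\fp$. Its pull-back to $\Spec S$ extends $\phi$.
\end{proof}

\section{Local rings of small multiplicity}\label{s4}

By Proposition \ref{p1.2}, the pair $(\mM_d,\mU_d)$ satisfies
\eqref{eq:3.1} with $k=\Q$ and $c=c(d)$. In view of \eqref{eq:1.1}, Theorem
\ref{t3.4} gives the following result.

\begin{thm}\label{t4.1}
Let $X$ be a regular Noetherian $\Q$-scheme, and let $X^\circ\subset X$ be
an open subset whose complement has codimension $>N(d)$. Then every
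complete intersection covering of degree $d$ of $X^\circ$ extends uniquely
to a complete intersection covering of $X$.
\end{thm}

We can now prove our main result.

\begin{thm}\label{t4.2}
Let $R$ be an excellent local ring of multiplicity $e$ which contains $\Q$
and satisfies $(S_2)$. If $R$ is a complete intersection in codimension
$\leq N(e)$, then $R$ is a complete intersection.

In particular, a normal isolated complex analytic singularity of
multiplicity $e$ and dimension $>N(e)$ is a complete intersection.
\end{thm}

\begin{proof}
The map $R\to\widehat R$ is flat with regular fibres. So $\widehat R$
satisfies $(S_2)$, and it is a complete intersection in codimension
$\leq N(e)$ \cite{Av75}. Thus we may assume that $R$ is complete.

Take $S\subset R$ as in Proposition \ref{p1.3}. Then $R$ defines a complete
intersection covering of degree $e$ of an open set
$X^\circ\subset\Spec S$ whose complement has codimension $>N(e)$. By
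Theorem \ref{t4.1}, this covering is the restriction of a finite free
$S$-algebra $R'$ with complete intersection fibres. Both $R$ and $R'$ are
reflexive over $S$, so they are the algebras of their sections over
$X^\circ$. Hence $R\simeq R'$. Therefore $x_1,\dots,x_m$ is a regular
sequence on $R$, and $R/(x_1,\dots,x_m)$ is a complete intersection. It
follows that $R$ is a complete intersection.

The last assertion holds because complex analytic local rings are
excellent.
\end{proof}

Hartshorne's local conjecture does not assume normality. In small
codimension we can remove this hypothesis as well.

\begin{thm}\label{t4.3}
Let $A$ be an excellent regular local ring of dimension $n$ which contains
$\Q$. Let $R=A/P$ be a domain of dimension $r$ and multiplicity $e$ with an
isolated singularity. If
\begin{equation}\label{eq:4.1}
2r\geq n+2,\qquad r>N(e),
\end{equation}
then $R$ is a complete intersection. In particular, this is true if
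$r>(2n-1)/3$ and $r>N(e)$.
\end{thm}

\begin{proof}
After completion, $A=K[[z_1,\dots,z_n]]$, and $R$ is reduced,
equidimensional, and regular on its punctured spectrum. Two distinct
components of $\Spec R$ would meet in dimension at least $2r-n>0$. So $R$
is a domain. For the same reason, $R\otimes_KK'$ is a domain for each
finite extension $K'$ of $K$.

Let $R'$ be the normalization of $R$. Then $R'\otimes_KK'$ is the
normalization of a complete local domain, so it is local for every such
$K'$. Thus $R'$ is local with residue field $K$. It coincides with $R$ over
the punctured spectrum, and its multiplicity is at most $e$. As $N$ is
nondecreasing, Theorem \ref{t4.2} shows that $R'$ is a complete
intersection. So we can write
\begin{equation}\label{eq:4.2}
R'=A[[y_1,\dots,y_\nu]]/(f_1,\dots,f_{n+\nu-r}),
\end{equation}
where $\nu$ is the embedding dimension of $R'/(z)R'$.

Suppose that $\nu\geq1$. Then the module of differentials $\Omega_{R'/A}$
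is nonzero, and it is supported at the closed point. By \eqref{eq:4.2}, it
is presented by a matrix of size $\nu\times(n+\nu-r)$. A proper ideal
generated by the maximal minors of such a matrix has height at most
$n-r+1$. Hence $r\leq n-r+1$, which contradicts \eqref{eq:4.1}. So $\nu=0$,
the map $A\to R'$ is surjective, and $R=R'$.

We turn to the last assertion. If $e=1$, then $R$ is regular by Nagata's
criterion. If $e\geq2$, then $r>N(2)=4$. As $3r\geq2n$, we get
$2r-n\geq r/2>2$, so \eqref{eq:4.1} holds.
\end{proof}

\begin{rem}\label{r4.4}
By Example \ref{x1.4}, Theorem \ref{t4.2} is false for $e\geq3$ if $N(e)$
is replaced by $e$. Even the Cohen--Macaulay property requires a bound
which is at least linear in $e$. We do not know whether the logarithm in
\eqref{eq:0.1}, which enters through \eqref{eq:1.3}, can be removed. For
cones over smooth subvarieties of projective space it can, by \cite{Pr26}.
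\end{rem}

\begin{rem}\label{r4.5}
The solvability in Proposition \ref{p1.2} fails in characteristic $p$,
since $\GL_2$ acts on $k[y_1,y_2]/(y_1^p,y_2^p)$. In our proof, the
reduction modulo $p$ takes place only after the filtration by line bundles
has been constructed over $\C$.
\end{rem}

\end{document}
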